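\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf The Exact Decay Rate of Dyon Bound States\\ in N=4 Supersymmetry}
\vskip .3in
{\bf ABSTRACT}
\end{center}
\begin{quotation}
\noindent
For all relatively prime $p$ and $q$, we determine how fast the Bogomol'nyi bound state with electric charge $p$ and magnetic charge $q$ decays on the $SU(2)$ monopole moduli space. The state is unique, and its wave function has the exact exponential decay rate $[qk(q-k)]^{-1/2}$, where $k$ is the inverse of $p$ modulo $q$. Its tail consists of two clusters, of $k$ and $q-k$ monopoles. The upper bound comes from Nahm's equations and the matching lower bound from a residue formula. Nothing is assumed about the metric at infinity.
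\end{quotation}
\vskip .2in

\noindent
S-duality~\cite{mo,sen} requires the N=4 theory with gauge group $SU(2)$ to contain exactly one short multiplet for each pair of relatively prime electric and magnetic charges $(p,q)$. At weak coupling this is a statement in geometry~\cite{sen}. Let $M=M^0_q$ be the simply connected moduli space of strongly centred $q$-monopoles. It is a complete hyperk\"ahler manifold of dimension $4(q-1)$ with a free isometric action of $\Z_q$~\cite{ah}. A complex differential form $u$ on $M$ has {\em charge} $p$ if $\zeta^*u=\zeta^pu$ for all $q$-th roots of unity $\zeta$. The multiplets correspond to the $L^2$ harmonic forms of charge $p$. Throughout, $q\ge2$, $\gcd(p,q)=1$, and the unit of length is the inverse $W$ mass.

Sen~\cite{sen} wrote down the form for $q=2$. Porrati~\cite{por} gave an argument for its existence at every $q$. Using a factorization of the metric when the monopoles split into clusters of charges $j$ and $q-j$, he also obtained a Yukawa bound in their separation, with mass
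\[
\varepsilon_j=\dist(jp/q,\Z).
\]
Segal and Selby~\cite{ss} proved existence by topological methods. Hitchin~\cite{hit} showed that $L^2$ harmonic forms occur only in the middle degree, and proved uniqueness for $q=2$. Fritzsch, Kottke and Singer~\cite{fks} derived uniqueness for all coprime charges from a description of the metric at infinity whose proof they deferred to a sequel. Kottke and Rochon~\cite{kr} treated all $p$ at $q=3$ assuming the same description. These works do not determine how fast the wave function decays when $q\ge3$, and we know of no earlier lower bound for it.

The aim of this paper is to find the decay rate for all coprime charges. Define $k$ and $\kappa$ by
\[
0<k<q,\qquad kp\equiv1 \pmod q,\qquad \kappa=[\,qk(q-k)\,]^{-1/2}.
\]
Put $p_1=(kp-1)/q$ and $p_2=p-p_1$. Then $p_1/k$ and $p_2/(q-k)$ are the Farey parents of $p/q$.

A {\em configuration} is a point $x=(x_1,\dots,x_q)\in(\R^3)^q$ with $\sum x_i=0$, and $|x|^2=\sum|x_i|^2$. We compare configurations up to permutation. Below we attach to each $m\in M$ a configuration $x(m)$, which gives the positions of the monopoles up to an error $o(|x|)$. A {\em Farey configuration} $x_F(\vec Z)$ has $k$ points at $(q-k)\vec Z/q$ and $q-k$ points at $-k\vec Z/q$. Note that $\kappa|x_F(\vec Z)|=|\vec Z|/q$.

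If the points of $x$ coincide in groups of sizes $k_1,\dots,k_n$, the threshold for breaking up into these groups is
\[
E(x)=\min\Big\{\sum_a\frac{(n_a-k_ap/q)^2}{k_a}\;:\;n_a\in\Z,\ \sum_a n_a=p\Big\}.
\]
This function is bounded and homogeneous of degree zero, and $E(0)=0$. It is lower semicontinuous, since splitting a group cannot decrease it. The associated Agmon distance is
\[
\rho(x)=\inf_\gamma\int_\gamma\sqrt{E}\,|d\gamma|,
\]
where $\gamma$ runs over Lipschitz paths of configurations from $0$ to $x$. Finally, $r(m)$ denotes the Riemannian distance from a fixed point $m_0\in M$.

\medskip\noindent
{\bf Theorem.} {\em
\begin{enumerate}
\item[(a)] The $L^2$ harmonic forms of charge $p$ on $M$ are the multiples of a single nonzero form $\alpha$, of degree $2(q-1)$.
\item[(b)] For every $\delta>0$ there is a constant $C_\delta$ such that
\[
|\alpha(m)|\le C_\delta\exp\big[-(1-\delta)\max\{\rho(x(m)),\,\kappa r(m)\}\big].
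\]
\item[(c)] For every unit vector $e\in\R^3$ there are points $m_Z\in M$, defined for all large real $Z$, with $x(m_Z)=x_F(Ze)+o(Z)$, $\;\kappa r(m_Z)=Z/q+o(Z)$ and
\[
\log|\alpha(m_Z)|=-Z/q+o(Z).
\]
\end{enumerate}
In particular,
\[
\lim_{L\to\infty}\frac1L\log\sup_{r\ge L}|\alpha|=-\frac1{\sqrt{qk(q-k)}}.
\]}

Parts (b) and (c) are the main result. Part (a) is the statement of~\cite{fks}, proved here without their description of the metric. For $q=2$ we recover the decay $e^{-Z/2}$ of Sen's form. For $(p,q)=(2,5)$ the tail splits as $3+2$ and $\kappa=1/\sqrt{30}$.

Let us first make $\rho$ more explicit. Define a norm $\|x\|_F$ as the minimum of $\sum_i|\vec Z_i|/q$ over all ways of writing $x$ as a sum of permuted Farey configurations $x_F(\vec Z_i)$. We claim that
\begin{equation}\label{norms}
\rho(x)\ge\|x\|_F\ge\kappa|x|,\qquad E(x)\ge\kappa^2\ \hbox{ for }x\ne0,
\end{equation}
and that $\rho(x)=\kappa|x|$ only for Farey configurations.

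The inequality $\|x\|_F\ge\kappa|x|$, and its equality case, follow from the Euclidean triangle inequality. Next let $S$ be a set of $j$ labels and let $\nu=q\varepsilon_j$, so that $j\equiv\pm\nu k\pmod q$. Place the labels on a circle so that $S$ is an arc. Starting from the appropriate end of $S$, $\nu$ consecutive arcs of length $k$ cover either $S$ or its complement once more than the remaining labels. Hence the configuration $(1_S-j/q)\vec Z$ is a sum of $\nu$ Farey configurations with separation $\pm\vec Z$, and its norm is at most $\varepsilon_j|\vec Z|$.

If a configuration $v$ takes constant values $v_a$ on the groups $S_a$ of $x$, then $v=\sum_a(1_{S_a}-k_a/q)v_a$. Therefore
\begin{equation}\label{speed}
\|v\|_F\le\sum_a\varepsilon_{k_a}|v_a|\le\sqrt{E(x)}\,|v|.
\end{equation}
The velocity of a Lipschitz path has this form at almost every time, which gives $\rho\ge\|\cdot\|_F$. Taking $v=x$ gives $E\ge\kappa^2$.

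For two clusters of sizes $j$ and $q-j$ at separation $\vec Z$ one has exactly $\rho=\varepsilon_j|\vec Z|$. The straight path gives the upper bound. For the lower bound, let $h_1\ge\dots\ge h_q$ be the coordinates of the points along $\vec Z$. Since $|\varepsilon_{i+l}-\varepsilon_i|\le\varepsilon_l$, the function $\sum_i\varepsilon_i(h_i-h_{i+1})$ changes along any path at a rate at most $\sum_a\varepsilon_{k_a}|v_a|$, and (\ref{speed}) applies. Thus (b) proves the exponential rates proposed in~\cite{por}, for clusters of size $o(|\vec Z|)$. Part (c) shows that the smallest of them is attained.

We now recall the facts about $M$ that we shall use. By~\cite{hit83,nak}, $M$ is isometric, after a constant rescaling, to a moduli space of solutions of Nahm's equations
\[
T_1'+i[T_0,T_1]=i[T_2,T_3]\quad\hbox{and cyclic permutations},\qquad 0<s<1 .
\]
The $T_\mu$ are traceless Hermitian $q\times q$ matrices. They are smooth on $[0,1]$ except for poles $J_j/s$ and $J_j/(s-1)$ in $T_j$, $j=1,2,3$, where the $J_j$ are the spin $(q-1)/2$ matrices. One divides by $SU(q)$ gauge transformations equal to $1$ at both ends. The metric is induced by $\int_0^1\sum_\mu\tr\,\delta T_\mu^2\,ds$, and its curvature is bounded~\cite[Corollary 4.2]{bie}. The group $SU(2)$ acts isometrically, commutes with $\Z_q$, and rotates both $T=(T_1,T_2,T_3)$ and the complex structures.

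Given a choice of axes, put $A=T_1+iT_0$ and $B=T_2+iT_3$. The equations become a complex one and a real one:
\[
B'+[A,B]=0,\qquad \mu(A,B):=(A+A^*)'+[A,A^*]+[B,B^*]=0 .
\]
Take any solution of the complex equation with the above poles. The polynomial $b(z)=\det(z-B)$ does not depend on $s$; let $\hat b$ be its companion matrix. Let $u_0$ and $u_1$ be the solutions of $u'+Au=0$ that behave as $s^{(q-1)/2}$ and $(1-s)^{(q-1)/2}$ times fixed lowest weight vectors of $J_1$. The matrices
\[
U_i=(u_i,Bu_i,\dots,B^{q-1}u_i)
\]
are parallel frames, and we normalize the fixed vectors so that $\det U_i=1$. Then $U_1=U_0F$, where $F=f(\hat b)$ for a unique polynomial $f$ of degree less than $q$.

Donaldson's theorem~\cite{don,hur} says that $(b,f)$ identifies $M$ biholomorphically with the affine variety of pairs such that $b$ is monic of degree $q$, its roots sum to zero, and $\det f(\hat b)=1$. The element $\zeta\in\Z_q$ multiplies $f$ by $\zeta$. As in any K\"ahler quotient, the length of a tangent vector is the least $L^2$ norm of a smooth variation $(\delta A,\delta B)$ that solves the linearized complex equation and induces the given $(\delta b,\delta f)$.

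The proof has five steps.
\begin{enumerate}
\item We estimate the solutions of Nahm's equations, define $x(m)$, and show that algebraic subvarieties of $M$ have polynomial volume growth.
\item We show that the phases of well separated clusters act almost isometrically, and deduce a local lower bound for the Laplacian.
\item We use these actions to prove (a), and to show that $\alpha$ has a nonzero period on a certain complex submanifold.
\item We prove (b) by Agmon's method.
\item We prove (c) by expressing the period as a flux through an arbitrarily large sphere.
\end{enumerate}
Below, $C$ and $c$ denote positive constants that do not depend on the point of $M$. The norm $|\cdot|$ on matrices is the Hilbert--Schmidt norm.

\medskip\noindent
{\em Step 1.} Let $R(m)$ be $2$ plus the largest modulus of an eigenvalue of $B$, maximized over all choices of axes. We work in the gauge $T_0=0$. This conjugates the residues at $s=1$ by a unitary matrix, and every estimate at $s=0$ has a counterpart at $s=1$.

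We shall use one identity several times. If $v'=-{\cal A}v$ and ${\cal B}v=0$ in a Hermitian vector space, direct differentiation gives
\begin{equation}\label{convex}
(|v|^2)''=|({\cal A}+{\cal A}^*)v|^2+|{\cal B}^*v|^2-\langle\mu({\cal A},{\cal B})v,v\rangle .
\end{equation}
In the adjoint representation, with $v=B$, it gives $(|B|^2)''\ge|[B,B^*]|^2$. A nonzero nilpotent matrix is not normal. So, by compactness and scaling, $|[B,B^*]|\ge c|B|^2$ whenever $|B|\ge CR$. As in~\cite{sim}, compare $|B|^2$ on $|s-s_0|<l$ with the supersolution
\[
CR^2+Cl^2\,[l^2-(s-s_0)^2]^{-2}.
\]
The maximum principle, applied for each choice of axes, yields
\begin{equation}\label{rough}
|T(s)|\le C\big(R+1/\min(s,1-s)\big).
\end{equation}

Near the pole we need the sharper bound
\begin{equation}\label{pole}
|T(s)-J/s|\le CR,\qquad 0<s\le1/2 .
\end{equation}
For $s\ge1/R$ it follows from (\ref{rough}). For $s\le1/R$ we follow Kronheimer~\cite{kro}. The triple $S=sT$ is uniformly bounded, and in the time $\tau=\log s$ it solves
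\[
\dot S=\nabla\Psi(S),\qquad \Psi=\tfrac12|S|^2+i\tr S_1[S_2,S_3].
\]
The critical points are the representations of $su(2)$, where $\Psi=|S|^2/6$. The largest critical value is taken only on the orbit of $J$. The Hessian at $J$ is $1$ plus the spin-orbit coupling on $\R^3\otimes su(q)$. Its eigenvalues are $j+1$, $0$ and $-j$ for $j=1,\dots,q-1$, and its kernel is tangent to the orbit. Hence $|\nabla\Psi|^2\ge3(\Psi-\Psi(J))$ in a neighbourhood of the orbit.

Along our trajectory $\Psi$ increases from $\Psi(J)$ and is bounded. Outside the neighbourhood it increases at a rate at least $c$, so the trajectory spends a uniformly bounded time there. Therefore $\Psi-\Psi(J)\le C(sR)^3$. Summing $\int|\dot S|$ over unit time intervals, and using $\dot\Psi=|\dot S|^2$, we get $|S-J|\le C(sR)^{3/2}$. This proves (\ref{pole}).

Now choose a commuting traceless Hermitian triple $D$ nearest to $T(1/2)$, and {\em define $x(m)$ to be its joint spectrum}. For every compact interval $I\subset(0,1)$ we claim that, as $R\to\infty$,
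\begin{equation}\label{comm}
\sup_I|T-D|=o(R),\qquad\int_I|T'|=o(R).
\end{equation}
Indeed, Nahm's equations give $(|T|^2)''=6|T'|^2$. With (\ref{rough}), this gives $\int_I|T'|^2=O(R^2)$. So along a subsequence of any sequence with $R\to\infty$, $T/R$ converges locally uniformly. The limit commutes at each $s$, because the commutators equal $T'$. The norm of a commuting triple is determined by the eigenvalues of the matrices $B$, so the norm of the limit does not depend on $s$. Integrating $(|T|^2)''=6|T'|^2$ against a test function now gives $\int_I|T'|^2=o(R^2)$, and (\ref{comm}) follows.

In particular $|x|$ is comparable to $R$ when $R$ is large. For every choice of axes, the roots of $b$ are the projections of the $x_i$ to the $(2,3)$ plane, up to $o(R)$. This is why we regard the $x_i$ as positions. Moreover,
\begin{equation}\label{lip}
\dist(x(m),x(\tilde m))\le\dist(m,\tilde m)+o(R(m)+R(\tilde m)).
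\end{equation}
To see this, lift a minimizing geodesic horizontally. This gives representatives with $\|T-\tilde T\|_{L^2}\le\dist(m,\tilde m)$. For commuting triples,
\[
|D-\tilde D|^2=\sum_{i,j}|V_{ij}|^2|x_i-\tilde x_j|^2
\]
with $V$ unitary. By Birkhoff's theorem this is at least $\dist(x,\tilde x)^2$. Now use (\ref{comm}) and let $I$ exhaust $(0,1)$. It follows from (\ref{lip}) that $|x|\le r+o(r)$ and $R\le C(1+r)$.

We turn to the frames. For $s\le1/R$, (\ref{pole}) gives $|u_0|\le Cs^{(q-1)/2}$ and $|B|\le C/s$. Since $\det U_0=1$, it follows that
\begin{equation}\label{frame}
U_0(s)=N(s)\,{\rm diag}\big(s^{(q-1)/2-j}\big)_{0\le j<q},\qquad |N^{\pm1}|\le C .
\end{equation}
Parallel transport and (\ref{rough}) then give $|U_0(s)^{\pm1}|\le CR^qe^{CRs}$ for $1/R\le s\le1-1/R$. The same holds for $U_1$, with $1-s$ in place of $s$. In particular $|F^{\pm1}|\le e^{CR}$. So the sets $\{R\le L\}$ are compact.

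Let $h_1\ge\dots\ge h_q$ be the first coordinates of the $x_i$. Then
\begin{equation}\label{height}
\log|\wedge^jF|\le h_1+\dots+h_j+o(R),\qquad\log|F|=h_1+o(R).
\end{equation}
For the proof write $F=U_0(\epsilon)^{-1}{\cal T}U_1(1-\epsilon)$, where ${\cal T}$ is the transport from $1-\epsilon$ back to $\epsilon$. The outer factors change the logarithms by $O(\epsilon R+\log R)$. The growth rate of $\wedge^j{\cal T}$ is at most the sum of the $j$ largest eigenvalues of $T_1$. With (\ref{comm}) and $\epsilon\to0$, this gives the inequality.

Conversely, transport backwards the top eigenvector $v$ of $T_1(1-\epsilon)$. Its growth rate is $\langle T_1v,v\rangle/|v|^2$. By the Cauchy--Schwarz inequality, the backward derivative of this rate is at least $-|T_1'|$. So the rate stays above $h_1-o(R)$, which gives the equality. As a consequence,
\begin{equation}\label{proper}
R\le C\big(1+\max\{|z|:b(z)=0\}+\log|F|\big).
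\end{equation}

We also need a crude upper bound on the metric. A tangent vector $v$ satisfies
\begin{equation}\label{crude}
|v|\le e^{CR}(|\delta b|+|\delta F|).
\end{equation}
Write $A=-U_0'U_0^{-1}$ and $B=U_0\hat bU_0^{-1}$. Vary $(b,F)$, keeping $U_0$ fixed for $s\le1/3$ and $U_1=U_0F$ fixed for $s\ge2/3$, with a cutoff in between. Near $s=0$ we have $\delta A=0$ and $\delta B=U_0\,\delta\hat b\,U_0^{-1}$. Only the last column of $\delta\hat b$ is nonzero, so by (\ref{frame}) $\delta B$ has no pole. The same holds at $s=1$, and the bounds on the frames give (\ref{crude}).

Finally, let $\Sigma$ be a closed algebraic subvariety of $M$ of pure dimension $n$, with degree $\deg\Sigma$ in the coordinates $(b,F)$. We claim that
\begin{equation}\label{volume}
\vol(\Sigma\cap\{R\le L\})\le C\deg\Sigma\;L^{2n},\qquad L\ge2 .
\end{equation}
As in~\cite{hit}, the K\"ahler form $\omega$ of the first complex structure is $d\sigma$. Here $\sigma$ is, up to sign, the contraction of the second K\"ahler form with the generator of rotations about the third axis. This generator is represented by $\delta T=(-T_2,T_1,0)$ plus an infinitesimal gauge transformation. The latter can be taken linear in $s$, with end values that cancel the poles. Hence $|\sigma|\le CR$ by (\ref{pole}).

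Now rescale the coordinates. Divide the coefficient of $z^{q-j}$ in $b$ by $(CL)^j$, divide $F$ by $e^{CL}$, and call the result $w$. For a suitable $C$, $R\le L$ implies $|w|\le1$. By (\ref{proper}), $|w|\le2$ implies $R\le C'L$. Let $\omega_0$ be the flat K\"ahler form in $w$, let $\varphi(|w|)$ be a cutoff supported in $|w|<2$, and put $\Omega=\omega^{j-1}\wedge\omega_0^{n-j}$. Stokes' theorem and the Cauchy--Schwarz inequality for the positive form $\Omega$ give
\[
\int_\Sigma\varphi^2\omega\wedge\Omega=-2\int_\Sigma\varphi\,d\varphi\wedge\sigma\wedge\Omega
\le CL\Big(\int_{\Sigma\cap{\rm supp}\,\varphi}\omega_0\wedge\Omega\Big)^{1/2}\Big(\int_\Sigma\varphi^2\omega\wedge\Omega\Big)^{1/2}.
\]
So one factor $\omega$ can be replaced by $CL^2\omega_0$ at the cost of enlarging the ball, as in the Chern--Levine--Nirenberg inequality~\cite{cln}. After $n$ such replacements we are left with the Euclidean volume of $\Sigma\cap\{|w|<2\}$. This is at most $C\deg\Sigma$, which proves (\ref{volume}).

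\medskip\noindent
{\em Step 2.} Fix a configuration $y$ with $|y|=1$ and groups of sizes $k_1,\dots,k_n$. Let $U(y,\eta)$ be the open set where $R>1/\eta$ and $T(1/2)/|T(1/2)|$ lies within $\eta$ of a conjugate of ${\rm diag}\,y$. Choose the axes so that the groups of $y$ have distinct projections to the $(2,3)$ plane. For small $\eta$, the roots of $b$ then fall into $n$ well separated groups. Let $P_a(s)$ be the corresponding spectral projectors of $B(s)$; they are parallel. The compact group
\[
{\cal G}=\Big\{(\lambda_a)\in U(1)^n:\prod_a\lambda_a^{k_a}=1\Big\}
\]
acts wherever the roots are so grouped, by fixing $b$ and multiplying $f(B)$ by $\sum\lambda_aP_a$. It is generated by $\Z_q$ and the elements $(e^{i\theta_a})$ with $\sum k_a\theta_a=0$. Let $V_\theta$ be the vector field generating the latter. We claim:

\smallskip
{\em Given $\delta>0$, if $\eta$ is small enough then on $U(y,\eta)$ the differential of every element of ${\cal G}$ has norm at most $1+\delta$, and}
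\begin{equation}\label{field}
|V_\theta|^2\le(1+\delta)\sum_ak_a\theta_a^2 .
\end{equation}

It suffices to consider a sequence with $R\to\infty$ and $x/|x|\to y$, and $\theta$ in a bounded set. By (\ref{comm}), $B/R$ approaches normal matrices, so
\[
|P_a|^2-k_a=\tfrac12|P_a-P_a^*|^2\to0
\]
locally uniformly in $s$. By (\ref{convex}), $(|P_a|^2)''\ge4|[A,P_a]|^2$. Integration against a test function shows that $[A,P_a]\to0$ in $L^2_{\rm loc}$.

Choose a smooth real function $\beta(s)$, compactly supported in $(0,1)$, with $\int\beta=1$ and $\int\beta^2<1+\delta/2$. Put
\[
\Theta=\sum_a\theta_aP_a,\qquad A_\theta=A+i\beta\Theta .
\]
The pair $(A_\theta,B)$ solves the complex equation and has the same poles as before. Its invariants are $b$ and $e^{i\Theta}f(B)$, so it represents the image of our point. The variation $(i\beta\Theta,0)$ represents $V_\theta$, which gives (\ref{field}).

The error in the real equation is
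\[
\mu(A_\theta,B)=i\beta'(\Theta-\Theta^*)-2i\beta[A,\Theta+\Theta^*]+\beta^2[\Theta,\Theta^*],
\]
and it tends to zero in $L^1$. Let $(\tilde A,\tilde B)$ be the true solution with the same invariants. The ratio $G=\tilde U_0U_0^{-1}=\tilde U_1U_1^{-1}$ of the frames of the two pairs is a complex gauge transformation between them. It has $\det G=1$ and $G(0)=G(1)=1$.

Apply (\ref{convex}) to $v=G$, with ${\cal A}v=\tilde Av-vA_\theta$ and ${\cal B}v=\tilde Bv-vB$. This gives an inequality of Donaldson's type~\cite{don},
\[
(\log|G|^2)''\ge-|\mu(A_\theta,B)| .
\]
Hence $|G|^2\le q+o(1)$. Since $\det G=1$, we conclude that $G^*G\to1$ uniformly.

The differential of the action sends $(\delta A,\delta B)$ to $(\delta A+i\beta\,\delta\Theta,\delta B)$, conjugated by $G$. Write $P_a$ as a contour integral of the resolvent, over a contour at distance of order $R$ from the spectrum. This shows that $|\delta\Theta|\le C|\delta B|/R$ on the support of $\beta$. So the differential has norm at most $1+o(1)$, and the claim is proved.

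The claim implies that the orbits through $U(y,\eta)$ have bounded diameter. By (\ref{lip}), after decreasing $\eta$ these orbits stay in the region where the claim holds. So on the saturation of $U(y,\eta)$, the metric agrees with its ${\cal G}$-average up to a factor $1+O(\delta)$.

Let $Q(u)=\|du\|^2+\|d^*u\|^2$. We deduce that, given $\delta$, for $\eta$ small and $u$ of charge $p$ compactly supported in $U(y,\eta)$,
\begin{equation}\label{gap}
Q(u)\ge(1-\delta)E(y)\|u\|^2 .
\end{equation}
Decompose forms of charge $p$ under ${\cal G}$. The characters that occur are $\prod\lambda_a^{n_a}$ with $\sum n_a=p$. For such a character take $\theta_a=n_a/k_a-p/q$. On the corresponding component the Lie derivative along $V_\theta$ is $iE'$, where
\[
E'=\sum_ak_a\theta_a^2\ge E(y).
\]
Define $H=\iota_{V_\theta}/iE'$ on this component. Then $dH+Hd=1$, by Cartan's formula.

In the averaged metric the components are orthogonal, and $|\iota_Vu|^2+|V^\flat\wedge u|^2=|V|^2|u|^2$. So (\ref{field}) gives
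\[
\|Hu\|^2+\|H^*u\|^2\le(1+O(\delta))\|u\|^2/E(y).
\]
Returning to the true metric changes norms and adjoints by $O(\delta)$, so this bound persists. Now (\ref{gap}) follows from $\|u\|^2=\langle Hu,d^*u\rangle+\langle du,H^*u\rangle$, after renaming $\delta$.

\medskip\noindent
{\em Step 3.} Here we use the idea of Segal and Selby~\cite{ss} of joining an element of $\Z_q$ to the identity through cluster phases. For $\theta_a=2\pi(k_1/q-\delta_{a1})$, the flow $\Phi_\tau$ of $V_\theta$ reaches $\zeta=e^{2\pi ik_1/q}$ at $\tau=1$. Since $0<k_1<q$ and $\gcd(p,q)=1$, we have $\zeta^p\ne1$. On forms of charge $p$, the operator
\[
(\zeta^p-1)^{-1}\int_0^1\Phi_\tau^*\,\iota_{V_\theta}\,d\tau
\]
is then a homotopy from the identity to zero over $U(y,\eta)$. By Step 2 it is bounded on $L^2$. It is also {\em local} in the following sense: its value at a point depends only on $u$ in a ball of fixed radius, and is bounded by $C\sup|u|$ on that ball.

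By compactness of the unit sphere of configurations, finitely many sets $U(y_i,\eta_i/3)$ cover $M$ outside a compact set, where Step 2 applies to $U(y_i,\eta_i)$. By (\ref{lip}) the overlaps become arbitrarily wide at infinity. So there are smooth $\Z_q$-invariant cutoffs $\psi_i$, supported in $U(y_i,\eta_i)$, with $d\psi_i\to0$ at infinity. They can be chosen so that any ball of fixed radius, far enough out, lies in one of the sets $\{\psi_i=1\}$.

Let $H_i$ be the above homotopy for $y_i$, and put
\[
K_i=1-d\,\psi_iH_i-\psi_iH_i\,d=1-\psi_i-d\psi_i\wedge H_i .
\]
Each $K_i$ is local and commutes with $d$, and $K_iu$ vanishes in the interior of $\{\psi_i=1\}$. Hence the product $K=K_1K_2\cdots$ maps every form to one supported in a fixed compact set. Moreover
\begin{equation}\label{homotopy}
1-K=d{\cal H}+{\cal H}d,\qquad{\cal H}=\sum_iK_1\cdots K_{i-1}\psi_iH_i,
\end{equation}
and ${\cal H}$ is local and bounded on $L^2$.

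Let $Y_0\subset M$ be the fibre $b=z^q$. It consists of $q$ copies of $\C^{q-1}$, labelled by $f(0)\in\Z_q$. On any other fibre $b$ has at least two distinct roots, so the above flow is defined on that fibre. Then $\zeta$ acts trivially on its compactly supported cohomology, which therefore has no part of charge $p$. The Leray spectral sequence of $b$ gives $H^*_c(M\setminus Y_0)_p=0$. So restriction is an isomorphism
\begin{equation}\label{top}
H_c^*(M)_p\cong H_c^*(Y_0)_p=\C,\qquad\hbox{in degree }2(q-1).
\end{equation}
This dimension was first computed in~\cite{ss}.

An $L^2$ harmonic form $\alpha$ is closed and coclosed, because $M$ is complete. By (\ref{homotopy}), $\alpha=K\alpha+d{\cal H}\alpha$. If $K\alpha$ is zero in $H_c^*(M)$, then $\alpha$ is the differential of an $L^2$ form, and so $\alpha=0$. Thus the harmonic forms of charge $p$ inject into (\ref{top}).

Conversely, (\ref{homotopy}) shows that a compactly supported generator of (\ref{top}) is not exact. It differs from its harmonic projection by a limit of exact forms, which is exact by de Rham's theorem. So the projection is nonzero. This proves (a).

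The Laplacian preserves bidegree, so by uniqueness $\alpha$ has pure type. Since $K\alpha$ generates (\ref{top}),
\begin{equation}\label{period}
\int_{Y_0}f(0)^{-p}\,K\alpha\ne0 .
\end{equation}
Also, $SU(2)$ preserves the line spanned by $\alpha$, so it fixes $\alpha$.

\medskip\noindent
{\em Step 4.} We follow Agmon~\cite{agm}. Given a small $\eta>0$, take a cover as in Step 3 with all $\eta_i\le\eta$, on which (\ref{gap}) holds with $\delta=\eta$. Normalize the cutoffs, and add a compactly supported $\varphi_0$, to get a partition $\sum\varphi_i^2=1$. Put
\[
E_\eta=(1-3\eta)\Big(\kappa^2\varphi_0^2+\sum_{i\ge1}E(y_i)\varphi_i^2\Big)\ge(1-3\eta)\kappa^2 .
\]
The localization formula $Q(u)=\sum Q(\varphi_iu)-\sum\int|d\varphi_i|^2|u|^2$ and (\ref{gap}) give
\[
Q(u)\ge\int(E_\eta+\eta\kappa^2)|u|^2-C_\eta\int_{M_\eta}|u|^2
\]
for $u$ of charge $p$ in the domain of $Q$, with $M_\eta$ compact.

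Let $W_\eta$ be the distance from the orbit $\Z_qm_0$ in the metric of $M$ multiplied by $E_\eta$, so that $|dW_\eta|^2\le E_\eta$. For a bounded Lipschitz function $W$ we have $Q(e^W\alpha)=\int|dW|^2e^{2W}|\alpha|^2$. Take $W=\min(W_\eta,l)$ and let $l\to\infty$. The result is $e^{W_\eta}\alpha\in L^2$.

Since the curvature is bounded, the Bochner formula shows that $e^{C\tau}|\alpha|^2$ is subharmonic on $M\times\R$. This manifold is Ricci flat, so the mean value inequality~\cite{ls} applies. By volume comparison, a unit ball at $m$ has volume at least $c(1+r)^{-4q}$. Hence
\begin{equation}\label{mean}
|\alpha(m)|^2\le C(1+r)^{4q}\int_{B(m,1)}|\alpha|^2\le C_\eta(1+r)^{4q}e^{-2W_\eta(m)} .
\end{equation}

Clearly $W_\eta\ge\sqrt{1-3\eta}\,\kappa r-C$, which absorbs the power of $r$. To prove (b), it remains to show that for each $\delta$ there is an $\eta$, as small as we like, for which $W_\eta-(1-\delta)\rho(x)$ is bounded below.

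Suppose not. Then there are $\eta_n\to0$ and points $m_n$ with
\[
W_{\eta_n}(m_n)\le(1-\delta)\rho(x(m_n)),
\]
where $L_n=|x(m_n)|$ may be taken as large as we please in terms of $\eta_n$. The minimizing paths to $m_n$ have Riemannian length $O(L_n)$. Parametrize them by length divided by $L_n$, and divide their images under $x$ by $L_n$.

By (\ref{lip}), a subsequence of these images converges to a path $\gamma$ of speed at most $1$, from $0$ to a unit configuration $y$. The path lies in the quotient by permutations, and lifts to ordered configurations with the same speed. Where $\gamma(\tau)\ne0$, the centres $y_i$ that contribute to $E_{\eta_n}$ at time $\tau$ converge to $\gamma(\tau)/|\gamma(\tau)|$. So by lower semicontinuity, $\liminf E_{\eta_n}\ge E(\gamma(\tau))$ at every $\tau$. Fatou's lemma now gives
\[
\liminf W_{\eta_n}(m_n)/L_n\ge\rho(y)>0 .
\]
Since $\rho$ is continuous and homogeneous, this is a contradiction, and (b) is proved.

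\medskip\noindent
{\em Step 5.} For the ground state of a scalar Schr\"odinger operator, lower bounds on the decay come from positivity~\cite{cs}. That is not available for forms, and we use holomorphy in its place.

For $t\in\C$ put
\[
z_1=(q-k)t/q,\qquad z_2=-kt/q,\qquad b_t=(z-z_1)^k(z-z_2)^{q-k},
\]
and consider
\[
Y=\{(t,f):\deg f<q,\ f(z_1)^kf(z_2)^{q-k}=1\}.
\]
This is a complex manifold of dimension $q$, and $t:Y\to\C$ is a submersion. Its fibres $Y_t$ are the fibres $b=b_t$ of $M$, and they have uniformly bounded degree. The map $(t,f)\mapsto(b_t,f)$ sends $Y$ properly onto an algebraic subvariety of $M$. For $t\ne0$ it is an immersion and at most two-to-one. We pull forms and the metric back to $Y$. By (\ref{volume}), the parts of $Y$ and of $Y_t$ where $r\le L$ have volume at most $L^C$ for large $L$, uniformly in $t$.

The function
\[
\chi=f(z_1)^{-p_1}f(z_2)^{-p_2}
\]
is holomorphic on all of $Y$, and equals $f(0)^{-p}$ on $Y_0$. The equation of $Y$ and $kp-qp_1=1$ give $|\chi|=|f(z_1)|^{1/(q-k)}$. Now $f(z_1)^k$ is an eigenvalue of $\wedge^kF$. So (\ref{height}) and the Cauchy--Schwarz inequality give
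\begin{equation}\label{growth}
\log|\chi|\le\frac{h_1+\dots+h_k}{k(q-k)}+o(R)\le\kappa|x|+o(R).
\end{equation}
For the second inequality, note that $h_1+\dots+h_k$ is the scalar product of $x$, suitably ordered, with $x_F(e_1)$, where $e_1$ is the first basis vector of $\R^3$.

Let $\varphi_L$ be a smooth cutoff on $M$, equal to $1$ for $r\le L$ and to $0$ for $r\ge L+2$, with $|d\varphi_L|\le1$. By (b), both $\alpha$ and ${\cal H}\alpha$ decay exponentially in $r$, while $Y_0$ has polynomial volume growth. Hence (\ref{homotopy}), (\ref{period}) and Stokes' theorem give
\[
\lim_{L\to\infty}\int_{Y_0}\varphi_L\chi\alpha=\int_{Y_0}\chi\,K\alpha\ne0 .
\]
In particular $\alpha$ restricts to a nonzero top form on a complex manifold of dimension $q-1$, so its type is $(q-1,q-1)$.

The form $\chi\,\alpha\wedge dt/t$ is therefore closed on $Y\setminus Y_0$. Indeed, its differential $d\chi\wedge\alpha\wedge dt/t$ has type $(q+1,q-1)$, and $\dim_\C Y=q$. Applying Stokes' theorem on $|t|>\epsilon$ and letting $\epsilon\to0$, we obtain the residue formula
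\begin{equation}\label{residue}
\int_Yd\varphi_L\wedge\chi\,\alpha\wedge\frac{dt}{t}=\pm2\pi i\int_{Y_0}\varphi_L\,\chi\,\alpha .
\end{equation}
The right side stays away from zero as $L\to\infty$, while the left side involves $\alpha$ only on the shell $L\le r\le L+2$.

To use this we show that, for large $L$,
\begin{equation}\label{mass}
\int_{Y\cap\{r\le L+2\}}\frac{|dt|}{|t|}\,d\vol\le L^C .
\end{equation}
On this region $|t|\le CL$. By the coarea formula, $|dt|^2d\vol$ is a constant multiple of the volume form of $Y_t$ times $d^2t$. So by the Cauchy--Schwarz inequality, the part $|t|>\epsilon$ contributes at most $L^C(\log(CL/\epsilon))^{1/2}$.

For the remaining part, consider the tangent vector to $Y$ with $\delta t=1$ and $\delta f=\lambda f$, where $\lambda$ is fixed by the equation of $Y$. The coefficients of $f$ are entries of $F$, and $1/f(z_a)$ is an eigenvalue of $F^{-1}$. So $|\lambda|\le e^{CL}$, and by (\ref{crude}) this vector has length at most $e^{CL}$. Hence $|dt|^{-1}\le e^{CL}$. By the coarea formula, the part $|t|<\epsilon$ contributes at most $\epsilon e^{C'L}$. The choice $\epsilon=e^{-C'L}$ proves (\ref{mass}).

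By (\ref{residue}) and (\ref{mass}), for every large $L$ there is a point of $Y$ with $L\le r\le L+2$ at which $|\chi|\,|\alpha|\ge L^{-C}$. At this point, (b), (\ref{growth}) and (\ref{lip}) give
\[
\kappa L\le-\log|\alpha|+o(L)\le\frac{h_1+\dots+h_k}{k(q-k)}+o(L)\le\kappa|x|+o(L)\le\kappa L+o(L).
\]
So every inequality in this chain is an equality up to $o(L)$. Near equality in the Cauchy--Schwarz inequality forces $x=x_F(Ze_1)+o(L)$ with $Z=q\kappa L$. Also $\log|\alpha|=-Z/q+o(L)$. Since $\alpha$ is invariant under rotations, $e_1$ may be replaced by any unit vector. This proves (c) and completes the proof of the theorem.

\medskip
We close with two consequences and a limitation.

First, {\em $\|\cdot\|_F$ is the best norm that can appear in the exponent}. By (b) and (\ref{norms}),
\[
|\alpha|\le C_\delta\,e^{-(1-\delta)\|x\|_F}\qquad\hbox{for every }\delta>0 .
\]
Conversely, suppose $|\alpha|\le Ce^{-\|x\|}$ for some permutation invariant norm. Then (c) gives $\|x_F(\vec Z)\|\le|\vec Z|/q$, and so $\|\cdot\|\le\|\cdot\|_F$. For $p=1$ the optimal norm is $q^{-1}\min_{c\in\R^3}\sum_i|x_i-c|$.

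Second, normalize $\alpha$ and regard $|\alpha|^2$ as a probability density. Then {\em the probability that $|x|>L$ is $e^{-2\kappa L+o(L)}$. Given this event, $x/|x|$ lies in any fixed neighbourhood of the Farey configurations with probability tending to one.} The lower bound follows from (c) and the first inequality in (\ref{mean}). The upper bounds follow from (b) and the polynomial volume growth of $M$, because $\rho(x)/|x|$ exceeds $\kappa$ by a fixed amount outside such a neighbourhood.

The lower bound has been proved along the Farey configurations, which dominate the tail. We have not shown that $\rho$ gives the exact decay in the other directions, and we have not determined the subexponential prefactor.

\begin{thebibliography}{99}
\bibitem{mo} C. Montonen and D. Olive, Phys. Lett. B72 (1977) 117.
\bibitem{sen} A. Sen, Phys. Lett. B329 (1994) 217.
\bibitem{ah} M. Atiyah and N. Hitchin, {\em The Geometry and Dynamics of Magnetic Monopoles}, Princeton Univ. Press (1988).
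\bibitem{por} M. Porrati, Phys. Lett. B377 (1996) 67, hep-th/9505187.
\bibitem{ss} G. Segal and A. Selby, Commun. Math. Phys. 177 (1996) 775.
\bibitem{hit} N. Hitchin, Commun. Math. Phys. 211 (2000) 153, math/9909002.
\bibitem{fks} K. Fritzsch, C. Kottke and M. Singer, {\em Monopoles and the Sen Conjecture: Part I}, arXiv:1811.00601.
\bibitem{kr} C. Kottke and F. Rochon, Invent. Math. 236 (2024) 1083, arXiv:2103.16655.
\bibitem{hit83} N. Hitchin, Commun. Math. Phys. 89 (1983) 145.
\bibitem{nak} H. Nakajima, {\em Monopoles and Nahm's equations}, in {\em Einstein Metrics and Yang--Mills Connections}, Dekker, New York (1993) 193.
\bibitem{bie} R. Bielawski, {\em Curvature of hyperk\"ahler quotients}, Cent. Eur. J. Math. 6 (2008) 191, math/0702889.
\bibitem{don} S.K. Donaldson, Commun. Math. Phys. 96 (1984) 387.
\bibitem{hur} J. Hurtubise, Commun. Math. Phys. 120 (1989) 613.
\bibitem{sim} C. Simpson, J. Amer. Math. Soc. 3 (1990) 713.
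\bibitem{kro} P.B. Kronheimer, J. Diff. Geom. 32 (1990) 473.
\bibitem{cln} S.S. Chern, H. Levine and L. Nirenberg, in {\em Global Analysis (Papers in Honor of K. Kodaira)}, Univ. Tokyo Press (1969) 119.
\bibitem{agm} S. Agmon, {\em Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton Univ. Press (1982).
\bibitem{ls} P. Li and R. Schoen, Acta Math. 153 (1984) 279.
\bibitem{cs} R. Carmona and B. Simon, Commun. Math. Phys. 80 (1981) 59.
\end{thebibliography}
\end{document}
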